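\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{conjintro}[thmintro]{Conjecture}
\newtheorem{corintro}[thmintro]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}

\newcommand{\Zb}{\mathbf Z}
\newcommand{\Qb}{\mathbf Q}
\newcommand{\Cb}{\mathbf C}
\newcommand{\Fb}{\mathbf F}
\newcommand{\Eb}{\mathbf E}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Hc}{\mathcal H}
\newcommand{\one}{\boldsymbol 1}
\newcommand{\eps}{\varepsilon}
\setlist[enumerate]{label=(\roman*)}

\title[Symmetric random walks and irreducibility]{Symmetric random walks and the Bader--Muchnik irreducibility conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

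\begin{document}

\begin{abstract}
The Bader--Muchnik conjecture predicts that the Koopman representation on the Poisson boundary of a random walk is irreducible. Counterexamples with a drift on some solvable groups led to the proposal that the walk be assumed symmetric. We show that the conjecture fails, for a symmetric walk, on every countable group that has a non-trivial Poisson boundary at all. This covers all finitely generated groups that are not virtually nilpotent, including free groups. On each such group, the representation can be a sum of any prescribed finite number of irreducibles, or a factor representation of type~II or~III$_\lambda$. We also exhibit a simple random walk on a linear group for which the representation has no irreducible subrepresentation.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The irreducibility conjecture}
In their work on boundary representations, U.~Bader and R.~Muchnik~\cite{BM} ask:

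\begin{flushright}
\begin{minipage}{0.9\linewidth}
``\itshape Given a discrete group can one `classify' its measure class preserving (measurable) actions for which the quasi-regular representations are irreducible?\upshape''
\end{minipage}
\end{flushright}

\noindent
The candidates that they put forward come from random walks. Let $G$ be a countable group and let $\mu$ be a probability measure on $G$ that is \textbf{generating}, meaning that its support generates $G$ as a semigroup. We write $\kappa_\mu$ for the Koopman representation of $G$ on the $L^2$-space of the Poisson boundary of $\mu$, and call it the \textbf{Poisson representation}. Bader and Muchnik conjectured, in the wider setting of locally compact groups, that it is always irreducible.

M.~Bj\"orklund, Y.~Hartman and H.~Oppelmayer~\cite{BHO} found counterexamples on lamplighter groups and solvable Baumslag--Solitar groups. Those depend on a drift along a homomorphism to $\Zb$, which a symmetric walk cannot have. P.-E.~Caprace, M.~Kalantar and N.~Monod, whose structure theorem for type~I hyperbolic groups rests on the irreducibility of boundary representations, therefore suggested adding symmetry to the hypotheses~\cite[\S5.3]{CKM}. For countable groups the amended conjecture reads as follows.

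\begin{conjintro}\label{conj}
The Poisson representation of a symmetric generating probability measure is irreducible.
\end{conjintro}

There is a good deal of evidence for it. Irreducibility is known for symmetric nearest-neighbour walks on free products~\cite{FS}, and for the Lebesgue class on the Furstenberg boundary under a lattice~\cite{CS}. It is known for Patterson--Sullivan measures of negatively curved manifolds~\cite{BM}, of discrete hyperbolic groups~\cite{Gar} and of unimodular hyperbolic groups~\cite{Gla}, and for the Thurston measure under the mapping class group~\cite{Ma}. By~\cite{Gar} and~\cite{BHM}, Conjecture~\ref{conj} holds for finitely supported measures on hyperbolic groups; see also~\cite{Bou}. To our knowledge, no counterexample was available with a symmetric measure, nor with any measure on a hyperbolic group.

We show that Conjecture~\ref{conj} fails on every group for which it has any content. Recall that a group is \textbf{ICC} if it is non-trivial and all its non-trivial conjugacy classes are infinite. An \textbf{Araki--Woods factor} is an infinite tensor product of matrix algebras with respect to faithful states~\cite{AW}.

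\begin{thmintro}\label{thm:main}
Let $G$ be a countable group with an ICC quotient. Let $M$ be one of the following von Neumann algebras:
\begin{enumerate}
\item $\Cb^n$ for some $n\geq1$;
\item $L^\infty([0,1])$;
\item an infinite Araki--Woods factor.
\end{enumerate}
Then $G$ carries a symmetric probability measure $\mu$ of full support such that the commutant $\kappa_\mu(G)'$ is isomorphic to $M$.
\end{thmintro}

In case~(i), the representation $\kappa_\mu$ is the sum of exactly $n$ inequivalent irreducibles. In case~(ii) it is multiplicity-free and has no irreducible subrepresentation. Case~(iii) includes infinite multiples of an irreducible, factor representations of type~II, and factor representations of type~III$_\lambda$ for every $\lambda\in[0,1]$. By the theorems of J.~Glimm~\cite{Gli} and O.~Mar\'echal~\cite{Mar}, a group that is not type~I has representations of all these kinds. Theorem~\ref{thm:main} finds them among the representations that were expected to be irreducible.

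If $G$ has no ICC quotient, then all its Poisson boundaries are trivial~\cite{LZ,Jaw04}. We thus obtain the exact range of validity of the conjecture among countable groups.

\begin{corintro}\label{cor}
For a countable group $G$, the following assertions are equivalent.
\begin{enumerate}
\item $\kappa_\mu$ is irreducible for every generating measure $\mu$.
\item $\kappa_\mu$ is irreducible for every symmetric generating measure $\mu$.
\item $\kappa_\mu$ is type~I for every symmetric generating measure $\mu$.
\item $G$ has no ICC quotient.
\item The Poisson boundary of every generating measure is a point.
\end{enumerate}
A finitely generated group satisfies them if and only if it is virtually nilpotent.
\end{corintro}

The implication (v)~$\Rightarrow$~(iv) is the theorem of J.~Frisch, Y.~Hartman, O.~Tamuz and P.~Vahidi Ferdowsi~\cite{FHTV}. The new point is that each of (i), (ii) and (iii) implies (iv).

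\subsection{Importing commutants from amenable groups}
Theorem~\ref{thm:main} comes from a general transfer principle. Following W.~Jaworski~\cite{Jaw94}, a non-singular action of a group $H$ on a probability space $(Y,\lambda)$ is called \textbf{strongly approximately transitive}, or \textbf{SAT}, if $\sup_{h\in H}h\lambda(A)=1$ for every non-null set $A\subseteq Y$. Every Poisson boundary has this property. We denote the Koopman representation of $Y$ by $\kappa_Y$.

\begin{thmintro}\label{thm:transfer}
Let $G$ be a countable group with an ICC quotient. Let $H$ be any countable amenable group and $Y$ a SAT $H$-space. Then there is a symmetric probability measure $\mu$ of full support on $G$, with non-trivial Poisson boundary, such that
\[
\kappa_\mu(G)'\cong\kappa_Y(H)'.
\]
\end{thmintro}

No relation between $G$ and $H$ is assumed, and $Y$ may be the boundary of a walk with a drift. Thus whatever reducibility occurs for some random walk on some amenable group also occurs for a symmetric random walk on $G$.

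\subsection{Constructing the boundary before the walk}
The proof of Theorem~\ref{thm:transfer} has three steps.

First, we build a $G$-space $Z$, fibred with fibre $Y$, by a skew version of the $(C,F)$-construction of A.~del Junco~\cite{dJ} and A.~Danilenko~\cite{Dan}. Its building blocks consist of long words in elements that are almost free. These elements are variants of the switching elements of~\cite{FHTV} and~\cite{EK}. The words contain no repeated letter, so a letter and its inverse can be made to act on the fibres in unrelated ways. This is how we reconcile a drift on $Y$ with symmetry on $G$.

Second, we interleave blocks of another kind, which force every operator commuting with $G$ to preserve the fibres. This determines the commutant.

Third, we show that $Z$ is the Poisson boundary of a symmetric measure (Proposition~\ref{prop:realize}). The measure is an infinite convex combination, in the tradition of Kaimanovich--Vershik~\cite{KV}, Rosenblatt~\cite{Ros} and Willis~\cite{Wil}. The problem of making a given boundary measure stationary was treated in negative curvature by Connell--Muchnik~\cite{CM}. Chawla--Frisch~\cite{CF} first showed that the Poisson boundary of a free group can be larger than its Gromov boundary.

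\subsection{Simple random walks}
The measures above have infinite support, and we have no control on their moments or entropy. On hyperbolic groups, infinite support cannot be avoided, by the results already quoted. One might therefore hope to save Conjecture~\ref{conj} by requiring finite support. An independent construction rules this out as well.

Let $E_1,E_2,E_3$ be the three non-zero nilpotent matrices in $\mathrm M_2(\Fb_2)$.

\begin{thmintro}\label{thm:simple}
Let $\Gamma\leq\mathrm{SL}_4(\Fb_2[t])$ be generated by the twelve involutions
\[
\begin{pmatrix}1+tE_i&E_ib\\0&1\end{pmatrix},\qquad i\in\{1,2,3\},\quad b\in\mathrm M_2(\Fb_2),
\]
and let $\mu$ be the uniform measure on them. Then the centre of $\kappa_\mu(\Gamma)''$ is diffuse. In particular, $\kappa_\mu$ has no irreducible subrepresentation.
\end{thmintro}

As in~\cite{BHO}, reducibility comes from a contracted vector space over a local field. Here the contracted direction depends on the point at infinity, as it does for random walks on affine Lie groups~\cite{Rau}, and so no drift is needed.

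\setcounter{tocdepth}{1}
\tableofcontents

\section{Preliminaries}

\subsection{Non-singular actions}
A \textbf{$G$-space} is a standard Borel space $Z$ with a $G$-action and an invariant measure class. We regard $L^1(Z)$ as the space of absolutely continuous finite signed measures, with the total variation norm. The set of probability measures in $L^1(Z)$ is denoted by $\Pc(Z)$. For $b\in\ell^1(G)$ and $\rho\in L^1(Z)$, we set
\[
b*\rho=\sum_gb(g)\,g\rho,\qquad \check b(g)=b(g^{-1}).
\]
For any absolutely continuous measure $\rho$, multiplication by the square root of its density embeds $L^2(Z,\rho)$ isometrically in the space $L^2(Z)$ of the Koopman representation $\kappa_Z$.

The next two lemmas are standard; compare~\cite{Jaw94,Wil}.

\begin{lem}\label{lem:SAT}
For an $H$-space $(Y,\lambda)$, the following are equivalent.
\begin{enumerate}
\item $Y$ is SAT.
\item The convex hull of $H\lambda$ is dense in $\Pc(Y)$.
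\item For every finite $\mathcal A\subset\Pc(Y)$, every $\beta\in\Pc(Y)$ and every $\eps>0$, there is a finitely supported probability measure $\theta$ on $H$ with $\|\theta*\alpha-\beta\|<\eps$ for all $\alpha\in\mathcal A$.
\end{enumerate}
\end{lem}

\begin{proof}
Clearly (iii) implies (ii), and (ii) implies (i). If (iii) fails, the Hahn--Banach theorem gives real functions $\phi_\alpha\in L^\infty(Y)$ with
\[
\sup_h\sum_\alpha\int\phi_\alpha\,d(h\alpha)<\int\sum_\alpha\phi_\alpha\,d\beta.
\]
The essential range of $(\phi_\alpha)_\alpha$ contains a point whose coordinate sum is at least the right hand side. Let $A$ be the preimage of a small neighbourhood of that point. If $h_n\lambda(A)\to1$, then $h_n\alpha(A)\to1$ for each $\alpha$ by absolute continuity, contradicting the inequality. So (i) fails.
\end{proof}

\begin{lem}\label{lem:Poisson}
Let $\mu$ be a probability measure of full support on $G$, let $Z$ be a SAT $G$-space, and let $\nu\in\Pc(Z)$ satisfy $\mu*\nu=\nu$. Suppose that
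\[
|\langle u,b\rangle|\leq\|u\|_\infty\|b*\nu\|
\]
for all $b\in\ell^1(G)$ and all bounded $\mu$-harmonic functions $u$. Then $\nu$ represents the measure class of $Z$, and $(Z,\nu)$ is the Poisson boundary of $\mu$.
\end{lem}

\begin{proof}
The measure $\nu$ is quasi-invariant and $Z$ is ergodic, which gives the first claim. Consider the Poisson transform $\phi\mapsto(g\mapsto\int\phi\,d(g\nu))$ from $L^\infty(Z)$ to the bounded harmonic functions. It is isometric by SAT. It is onto by the hypothesis and the Hahn--Banach theorem. We obtain a unital equivariant isometry of $L^\infty(Z)$ onto the $L^\infty$-space of the Poisson boundary, carrying $\nu$ to the harmonic measure. By the Banach--Stone theorem it is an isomorphism of algebras.
\end{proof}

\subsection{Almost free elements}
In this subsection, $\Gamma$ is an ICC group. The first lemma is a version of the existence of super-switching elements~\cite{FHTV,EK}; we include a proof of the form that we need.

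\begin{lem}\label{lem:switch}
For every finite symmetric set $E\subset\Gamma$, there is $t\in\Gamma\setminus E$ such that $tbt,\,t^{-1}bt^{-1}\notin E$ for all $b\in E$, and $tbt^{-1},\,t^{-1}bt\notin E$ for all $b\in E\setminus\{e\}$.
\end{lem}

\begin{proof}
It suffices to treat $tbt$ and $tbt^{-1}$, since the other two conditions follow from these. Call a subset of $\Gamma$ \emph{thin} if it is covered by finitely many cosets of subgroups of infinite index. By B.~H.~Neumann's lemma~\cite{Neu}, the group $\Gamma$ is not thin. Let $X$ be the set of those $t$ that lie in $E$ or conjugate a non-trivial element of $E$ into $E$. It is thin because $\Gamma$ is ICC.

Suppose that every $t\notin X$ satisfies $tbt\in E$ for some $b\in E$. Fix a finite set $P\subset\Gamma$ with $|P|>|E|^2$. For each $t\notin XP^{-1}$, the pigeonhole principle gives $w\neq w'$ in $P$ and $b\in E$ with $twbtw=tw'btw'$. Put $s=twb$ and $d=b^{-1}w^{-1}w'b\neq e$. Then $s^2=(sd)^2$, so that $s^{-1}ds=d^{-1}$. For fixed $(w,w',b)$, this confines $t$ to a thin set. Hence $\Gamma$ is thin, a contradiction.
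\end{proof}

Let $D\subset\Gamma$ be a finite symmetric set and let $t_1,\dots,t_K\in\Gamma$. A word in the alphabet $D\sqcup\{t_1^{\pm1},\dots,t_K^{\pm1}\}$ can be evaluated in $\Gamma$. It can also be evaluated in the free product of $\Gamma$ with the free group on the symbols $t_i$; we call it \textbf{freely trivial} if it is trivial there. The \textbf{multiplicity} of $i$ in a word is the total number of occurrences of $t_i$ and $t_i^{-1}$.

\begin{lem}\label{lem:free}
Given $D$ and integers $K,L\geq1$, there are $t_1,\dots,t_K\in\Gamma$ such that every word $w$ of length at most $L$ which is trivial in $\Gamma$ has the following properties.
\begin{enumerate}
\item If all multiplicities in $w$ are at most~$2$, then $w$ is freely trivial.
\item No multiplicity in $w$ equals~$1$.
\end{enumerate}
\end{lem}

\begin{proof}
We first construct an infinite sequence satisfying (i). Given $t_1,\dots,t_{k-1}$, let $E$ be the set of values of all words of length at most $L$ in the letters available so far, and choose $t_k$ by Lemma~\ref{lem:switch}.

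We verify (i) by induction on the largest index $k$ occurring in $w$; if no index occurs, there is nothing to prove. The index $k$ cannot occur just once, as $t_k\notin E$. Thus $w=v_1t_k^{\pm1}v_2t_k^{\pm1}v_3$, and $t_k^{\pm1}v_2t_k^{\pm1}=(v_3v_1)^{-1}\in E$. By the choice of $t_k$, the two signs are opposite and $v_2=e$ in $\Gamma$. Then also $v_1v_3=e$. By induction $v_2$ and $v_1v_3$ are freely trivial, and hence so is $w$.

The terms of this sequence are distinct. Now draw $K$ of its first $m$ terms independently and uniformly. With probability tending to~$1$ as $m\to\infty$, they are distinct, and so satisfy (i). Moreover, each of the finitely many words with a multiplicity equal to~$1$ is trivial with probability at most $1/m$. Hence both properties hold for some choice.
\end{proof}

\section{Poisson boundaries of symmetric random walks}

We call a $G$-space $Z$ \textbf{bilaterally SAT} if for every finite $\mathcal R\subset\Pc(Z)$, all $\rho_+,\rho_-\in\mathcal R$ and every $\eps>0$, there is a probability measure $\sigma$ on $G$ such that
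\[
\|\sigma*\rho-\rho_+\|<\eps\quad\text{and}\quad\|\check\sigma*\rho-\rho_-\|<\eps\qquad\text{for all }\rho\in\mathcal R.
\]
By Lemma~\ref{lem:SAT}, such a space is SAT.

\begin{prop}\label{prop:realize}
Let $N$ be an amenable normal subgroup of a countable group $G$, and set $\Gamma=G/N$. Let $Z$ be a bilaterally SAT $\Gamma$-space. Assume that there are Borel maps $f_k\colon Z\to\Gamma$ such that, for all $g\in\Gamma$ and $z\in Z$,
\begin{equation}\label{eq:equiv}
f_k(gz)=gf_k(z)\quad\text{for all large }k.
\end{equation}
Then there are a symmetric probability measure $\mu$ of full support on $G$ and a measure $\nu$ in the class of $Z$ such that $(Z,\nu)$ is the Poisson boundary of $\mu$.
\end{prop}

The pieces of $\mu$ are supplied by the following lemma.

\begin{lem}\label{lem:piece}
Under the hypotheses of Proposition~\ref{prop:realize}, let $\rho,\rho'\in\Pc(Z)$, let $B\subset\ell^1(G)$ be finite, and let $\eps>0$. There is a symmetric probability measure $\sigma$ on $G$ such that
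\[
\|\sigma*\rho'-\rho\|<\eps\quad\text{and}\quad\|b*\sigma\|<\|b*\rho\|+\eps\quad\text{for all }b\in B.
\]
\end{lem}

\begin{proof}
Let $\Gamma$ act on $\Gamma\times Z$ through the first factor, and set $\Phi_k(z)=(f_k(z),f_k(z)^{-1}z)$. Push-forward by $\Phi_k$ is a contraction from $L^1(Z)$ to $\ell^1(\Gamma;L^1(Z))$. It has the contraction $\delta_x\otimes\eta\mapsto x\eta$ as a left inverse. By~\eqref{eq:equiv} we have $\|\Phi_k(g\rho)-g\Phi_k(\rho)\|\to0$ for each $g$. We may therefore fix $k$ such that $\|b*\Phi_k(\rho)\|<\|b*\rho\|+\eps$ for all $b\in B$.

Using a finite partition of $Z$, approximate $\Phi_k(\rho)$ by a probability measure $\sum_{i=1}^rw_i\otimes\eta_i$, where the $\eta_i\in\Pc(Z)$ are mutually singular and the $w_i\in\ell^1(\Gamma)$ are positive and non-zero. If the approximation is close enough, then
\begin{equation}\label{eq:w}
\sum_i\|b*w_i\|<\|b*\rho\|+\eps\quad(b\in B),\qquad\Big\|\sum_iw_i*\eta_i-\rho\Big\|<\frac\eps2.
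\end{equation}
Here $b$ acts through its image $\bar b\in\ell^1(\Gamma)$. Let $(u_n)$ be an asymptotically left invariant sequence of probability measures on $N$. Then $\|a*u_n\|\to\|\bar a\|$ for all $a\in\ell^1(G)$. So after lifting each $w_i$ to $G$ and convolving it on the right with some $u_n$, we may assume that \eqref{eq:w} holds with $w_i\in\ell^1(G)$.

Since $Z$ is bilaterally SAT, there are probability measures $\sigma_{ij}$ on $G$ with
\[
\|\sigma_{ij}*\zeta-\eta_i\|<\eps/2\quad\text{and}\quad\|\check\sigma_{ij}*\zeta-\eta_j\|<\eps/2
\]
for each of the measures $\zeta=\check w_l*\rho'/\|w_l\|$. Replacing $\sigma_{ij}$ by $(\sigma_{ij}+\check\sigma_{ji})/2$, we arrange that $\check\sigma_{ij}=\sigma_{ji}$. Then
\[
\sigma=\sum_{i,j}w_i*\sigma_{ij}*\check w_j
\]
is a symmetric probability measure, since $\sum_i\|w_i\|=1$. We have $\|b*\sigma\|\leq\sum_i\|b*w_i\|$, and $\sigma*\rho'$ is within $\eps/2$ of $\sum_iw_i*\eta_i$. The lemma follows from~\eqref{eq:w}.
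\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:realize}]
Fix $\rho\in\Pc(Z)$, a dense sequence $(b_i)_{i\geq0}$ in $\ell^1(G)$, and a symmetric probability measure $\sigma_0$ of full support. Once $\sigma_0,\dots,\sigma_k$ have been chosen, put
\[
\mu_k=\sum_{j\leq k}2^{-j-1}\sigma_j,\qquad m_k=2^{-k-1}\sum_{n\geq0}\mu_k^{*n},\qquad\nu_k=m_k*\rho.
\]
Thus $m_k$ is a probability measure, and $2^{k+1}m_k$ is the convolution inverse of $\delta_e-\mu_k$. By Lemma~\ref{lem:piece}, choose a symmetric $\sigma_{k+1}$ such that
\begin{equation}\label{eq:choice}
\|\sigma_{k+1}*\nu_k-\rho\|<2^{-k},\qquad\|b_i*m_j*\sigma_{k+1}\|<\|b_i*\nu_j\|+2^{-k}\quad(i,j\leq k).
\end{equation}
Set $\mu=\sum_j2^{-j-1}\sigma_j$.

From $(\delta_e-\mu_k)*\nu_k=2^{-k-1}\rho$ we obtain
\[
(\delta_e-\mu_{k+1})*\nu_k=2^{-k-2}\big(\rho+(\rho-\sigma_{k+1}*\nu_k)\big).
\]
Inverting gives $\nu_k=\nu_{k+1}+m_{k+1}*(\rho-\sigma_{k+1}*\nu_k)$. Hence $(\nu_k)$ converges in norm to some $\nu\in\Pc(Z)$, and $\mu*\nu=\nu$.

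Next, let $\tau_k=m_k*\sum_{j>k}2^{k-j}\sigma_j$. Then $\delta_e-\tau_k=2^{k+1}m_k*(\delta_e-\mu)$. A bounded harmonic function $u$ annihilates $\ell^1(G)*(\delta_e-\mu)$. So for $k\geq i$, \eqref{eq:choice} gives
\[
|\langle u,b_i\rangle|=|\langle u,b_i*\tau_k\rangle|\leq\|u\|_\infty\big(\|b_i*\nu_k\|+2^{-k}\big).
\]
Let $k\to\infty$ and apply Lemma~\ref{lem:Poisson}.
\end{proof}

\section{Actions with a prescribed commutant}

Throughout this section, $\Gamma$ is a countable ICC group, $H$ is a countable amenable group and $(Y,\lambda)$ is a SAT $H$-space. Our goal is the following.

\begin{thm}\label{thm:space}
There is a free, bilaterally SAT $\Gamma$-space $Z$ admitting maps as in~\eqref{eq:equiv}, such that $\kappa_Z(\Gamma)'\cong\kappa_Y(H)'$.
\end{thm}

A \textbf{block} is a triple $(C,p,\omega)$, where $C\subset\Gamma$ is finite, $p$ is a probability measure with support $C$, and $\omega\colon C\to H$ is a map. Given $F\subset\Gamma$, the block is \textbf{$F$-injective} if the product map $F\times C\to\Gamma$ is injective.

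Let $\Gamma$ act on $\mathcal L=\ell^1(\Gamma;L^1(Y))$ by left translations. A block defines a positive $\Gamma$-equivariant contraction $Q$ of $\mathcal L$ by
\[
Q(\delta_g\otimes\alpha)=\sum_{c\in C}p(c)\,\delta_{gc}\otimes\omega(c)\alpha.
\]
We denote by $\mathcal L_1$ the convex hull of the elements $\delta_g\otimes\alpha$ with $g\in\Gamma$ and $\alpha\in\Pc(Y)$.

\subsection{Blocks for approximate transitivity}

\begin{prop}\label{prop:block1}
Let $F\subset\Gamma$, $E\subset H$ and $\mathcal R\subset\mathcal L_1$ be finite, and let $\eps>0$. There is an $F$-injective block $(C,p,\omega)$ with the following properties.
\begin{enumerate}
\item $\|(\omega_*p)*\delta_h-\omega_*p\|<\eps$ for all $h\in E$.
\item For all $\rho_+,\rho_-\in\mathcal R$, there is a probability measure $\sigma$ on $\Gamma$ such that
\[
\|Q(\sigma*\rho-\rho_+)\|<\eps\quad\text{and}\quad\|Q(\check\sigma*\rho-\rho_-)\|<\eps\qquad\text{for all }\rho\in\mathcal R.
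\]
\end{enumerate}
\end{prop}

\begin{proof}
Choose finite sets $D_0\subset\Gamma$ and $\mathcal A\subset\Pc(Y)$ such that $\mathcal R$ lies in the convex hull of the $\delta_x\otimes\alpha$ with $x\in D_0$ and $\alpha\in\mathcal A$. Let $D$ be a finite symmetric set containing $\{e\}\cup F\cup D_0^{-1}D_0$. For (ii), it suffices to find probability measures $\sigma_{\beta\beta'}$, for $\beta,\beta'\in\mathcal A$, with $\check\sigma_{\beta\beta'}=\sigma_{\beta'\beta}$ and
\begin{equation}\label{eq:goal}
\big\|Q\big(\sigma_{\beta\beta'}*(\delta_x\otimes\alpha)-\delta_e\otimes\beta\big)\big\|<\eps\qquad(x\in D,\ \alpha\in\mathcal A).
\end{equation}
Indeed, if $\rho_\pm=\sum r^\pm_{x,\beta}\,\delta_x\otimes\beta$, we can then take $\sigma=\sum r^+_{x,\beta}\,r^-_{x',\beta'}\,\delta_x*\sigma_{\beta\beta'}*\delta_{x'^{-1}}$.

\smallskip\noindent\emph{Step 1: a finite model for $H$.}
Let $\eta<\min\{\eps/8,1/2\}$ be positive. By Lemma~\ref{lem:SAT}, there are finitely supported probability measures $\theta_\beta$ on $H$ with $\|\theta_\beta*\alpha-\beta\|<\eta$ for all $\alpha,\beta\in\mathcal A$. Let $E'$ be the union of $E$ and their supports. As $H$ is amenable, there is a finite set $W\subset H$ with $|Wh^{-1}\setminus W|<\eta|W|$ for all $h\in E'$.

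Let $S$ be the symmetric group of $W$. For $h\in E'$, choose $\tilde h\in S$ such that $\tilde h(w)=wh^{-1}$ whenever $wh^{-1}\in W$. The map $h\mapsto\tilde h$ is injective because $\eta<1/2$. Let $\phi_\beta$ be the density of the image of $\theta_\beta$ under this map, with respect to the uniform probability on $S$. Fix $w_0\in W$.

\smallskip\noindent\emph{Step 2: the block.}
Let $J<n$ be integers and let $K\geq n$ be a multiple of $|S|^2$; all three are specified below. Take $t_1,\dots,t_K$ from Lemma~\ref{lem:free} with $L=4n$, and let $T$ be the set of the $2K$ letters $t_i^{\pm1}$. Choose a map $\pi\colon T\to S$ such that $i\mapsto(\pi(t_i),\pi(t_i^{-1}))$ takes every value in $S\times S$ equally often.

Let $\tau_1,x_1,\tau_2,x_2,\dots$ be independent, with $\tau_i$ uniform in $T$ and $x_i$ uniform in $D$. Consider the random formal words
\[
c_j=\tau_1x_1\tau_2\cdots x_{j-1}\tau_j.
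\]
For any word of this shape, set
\[
\pi(c_j)=\pi(\tau_1)\cdots\pi(\tau_j)\in S,\qquad\omega(c_j)=\pi(c_j)(w_0)\in W\subset H.
\]
The formal inverse $c_j^{-1}$ is a word of the same shape, with the same law as $c_j$. Since $(\pi(\tau_i),\pi(\tau_i^{-1}))$ is uniform in $S\times S$, the triples
\begin{equation}\label{eq:iid}
\big(x_i,\pi(c_i),\pi(c_i^{-1})\big),\qquad i\geq1,
\end{equation}
are independent and uniform in $D\times S\times S$.

Let $c=c_j$, where $j$ is uniform in $\{1,\dots,n\}$ and independent of the rest. Call $c$ \emph{simple} if all its multiplicities are at most~$1$. This fails with probability at most $n^2/2K$. Suppose that $c,c'$ are simple, that $f,f'\in D$, and that $fc=f'c'$ in $\Gamma$. By Lemma~\ref{lem:free}(i) the equality holds in the free product, where both sides are in normal form. Hence $f=f'$, and $c=c'$ as words.

We may thus identify the simple words with a subset $C\subset\Gamma$. Let $p$ be the law of $c$ conditioned on being simple. Then $(C,p,\omega)$ is an $F$-injective block. Its operator $Q$ is within $n^2/K$ in norm of the operator
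\[
\tilde Q(\delta_g\otimes\alpha)=\frac1n\sum_{j=1}^n\Eb\big[\delta_{gc_j}\otimes\omega(c_j)\alpha\big].
\]
Before conditioning, $\omega(c)$ is uniform in $W$. So the norm in (i) is at most $2\eta+2n^2/K$.

\smallskip\noindent\emph{Step 3: the estimate.}
Define
\[
\sigma_{\beta\beta'}=\frac1J\sum_{i=1}^J\Eb\big[\phi_\beta(\pi(c_i))\,\phi_{\beta'}(\pi(c_i^{-1}))\,\delta_{c_i}\big].
\]
This is a probability measure, and $\check\sigma_{\beta\beta'}=\sigma_{\beta'\beta}$. Fix $x,\alpha,\beta,\beta'$ and put
\[
\psi_i=|D|\,\one_{\{x_i=x\}}\,\phi_\beta(\pi(c_i))\,\phi_{\beta'}(\pi(c_i^{-1})),
\]
so that $\Eb\psi_i=1$. When $\psi_i\neq0$, let $h_i\in E'$ be defined by $\tilde h_i=\pi(c_i)$; otherwise let $h_i=e$.

For $j>i$, write $c_j=c_ix_ic_{ij}$. The word $c_{ij}$ is independent of $(c_i,x_i)$ and has the law of $c_{j-i}$. Therefore
\[
\tilde Q\big(\sigma_{\beta\beta'}*(\delta_x\otimes\alpha)\big)=\frac1{Jn}\sum_{i=1}^J\sum_{j=i+1}^{i+n}\Eb\big[\psi_i\,\delta_{c_j}\otimes\omega(c_{ij})\alpha\big].
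\]
Condition on a value of $(c_i,x_i)$ with $\psi_i\neq0$. Then $\omega(c_{ij})$ is uniform in $W$, and $\omega(c_j)=\tilde h_i(\omega(c_{ij}))$. Hence $\omega(c_{ij})=\omega(c_j)h_i$ with conditional probability at least $1-\eta$. Making this substitution costs at most $2\eta$ in norm. Restricting to the range $J<j\leq n$, both here and in the formula for $\tilde Q(\delta_e\otimes\beta)$, costs at most $2J/n$ in total. The remaining difference is
\[
\frac1n\sum_{j=J+1}^n\Eb\Big[\delta_{c_j}\otimes\omega(c_j)\Big(\frac1J\sum_{i=1}^J\psi_ih_i\alpha-\beta\Big)\Big].
\]
Consequently, the left hand side of~\eqref{eq:goal} is at most
\[
\Eb\Big\|\frac1J\sum_{i=1}^J\psi_ih_i\alpha-\beta\Big\|+2\eta+\frac{2J}n+\frac{2n^2}K.
\]
By~\eqref{eq:iid}, the random vectors $\psi_ih_i\alpha$ are independent and identically distributed. They take finitely many values and have mean $\theta_\beta*\alpha$, and their law does not depend on $n$ or $K$. By the law of large numbers, we can choose $J$ so that the first term is less than $2\eta$ for all $x,\alpha,\beta,\beta'$. We then choose $n$, and finally $K$, so that the last two terms are each less than $\eta$. This proves (i) and~\eqref{eq:goal}.
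\end{proof}

\subsection{Blocks for controlling the commutant}
For $q$ in the group algebra $\Cb\Gamma$, let $\|q\|_\wedge$ be the infimum of $\sum_i\|v_i\|_2\|w_i\|_2$ over all finite decompositions $q=\sum_iv_i^*w_i$ in $\Cb\Gamma$.

\begin{prop}\label{prop:block2}
Let $F\subset\Gamma$ be finite and let $\eps>0$. There is an $F$-injective block $(C,p,\omega)$ with $\omega\equiv e$ such that the element $a=\sum_c\sqrt{p(c)}\,c$ satisfies
\[
\|a^*xa\|_\wedge<\eps\qquad\text{for all }x\in F^{-1}F\setminus\{e\}.
\]
\end{prop}

\begin{proof}
Fix $J$ with $3/\sqrt J<\eps$, and put $n=J^2$. Let $D$ be a finite symmetric set containing $\{e\}\cup F\cup F^{-1}F$. For each $K$, take $t_1,\dots,t_K$ from Lemma~\ref{lem:free} with $L=4n+2$, and set
\[
u=\frac1{\sqrt K}\sum_{i=1}^Kt_i,\qquad a_0=\frac1{\sqrt n}\sum_{j=1}^nu^j,\qquad b=\frac1J\sum_{j=1}^Ju^j.
\]

We use the counting argument familiar from the free central limit theorem. Consider a monomial of length at most $L$ in $u$, $u^*$ and elements of $D$, with $m$ factors equal to $u$ or $u^*$. Its coefficient at $e$ is $K^{-m/2}$ times the number of choices of $m$ indices that give a trivial word. Compare this number in $\Gamma$ and in the free product. Choices with a multiplicity equal to~$1$ contribute to neither. Choices in which all non-zero multiplicities equal~$2$ contribute equally to both. There are only $O(K^{(m-1)/2})$ other choices. So the two coefficients differ by $o(1)$ as $K\to\infty$.

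In the free product, the elements $u^j$ are orthonormal. So are the elements $u^{*i}xu^j$ with $i,j\geq1$, for any fixed $x\in D\setminus\{e\}$. It follows that, in $\Cb\Gamma$,
\[
\|a_0\|_2\to1,\quad\|a_0^*xa_0\|_2\to1,\quad\|b\|_2\to\frac1{\sqrt J},\quad\limsup_K\|a_0-a_0b\|_2\leq\sqrt{\frac{2J}n}.
\]
The identity $a_0^*xa_0=(a_0^*xa_0)\,b+(a_0^*x)(a_0-a_0b)$ now yields
\[
\limsup_K\|a_0^*xa_0\|_\wedge\leq(1+\sqrt2)/\sqrt J<\eps.
\]

Finally, let $a_1$ be the part of $a_0$ that comes from words without a repeated index, and let $C$ be its support. By Lemma~\ref{lem:free}(i), these words have distinct values and $F\times C\to\Gamma$ is injective. Hence $\|a_1\|_2\to1$. Since $0\leq a_1\leq a_0$ coefficientwise, we get $\|a_0-a_1\|_2\to0$. For large $K$, the element $a=a_1/\|a_1\|_2$ therefore has the required property.
\end{proof}

\subsection{The space}
Fix exhaustions $(\Gamma_k)$ of $\Gamma$ and $(H_k)$ of $H$ by increasing finite sets containing $e$. Fix also a dense sequence $(\rho_i)_{i\geq1}$ in $\mathcal L_1$. Starting from $F_0=\{e\}$, we choose for each $k\geq1$ an $F_{k-1}$-injective block $(C_k,p_k,\omega_k)$, with operator $Q_k$, and then a finite set $F_k\subset\Gamma$.

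\begin{itemize}
\item If $k$ is odd, we apply Proposition~\ref{prop:block1} with $\eps=1/k$ and
\begin{align*}
\mathcal R&=\{Q_{k-1}\cdots Q_{j+1}\rho_i:\ i\leq k,\ 0\leq j<k\},\\
E&=\bigcup_{0\leq j<k}\omega_{k-1}(C_{k-1})\cdots\omega_{j+1}(C_{j+1})H_k.
\end{align*}
Empty products stand for the identity.
\item If $k$ is even, we apply Proposition~\ref{prop:block2} with $\eps=1/(k|F_{k-1}|)$. For each $x$ we fix a decomposition $a^*xa=\sum_iv_i^*w_i$ with $\sum_i\|v_i\|_2\|w_i\|_2<\eps$.
\end{itemize}
In both cases $F_k$ is chosen to contain $\Gamma_k\cup F_{k-1}\cup F_{k-1}F_{k-1}C_k$. If $k$ is even, we also require it to contain the supports of all the $v_i$ and $w_i$.

Equip
\[
Z_k=F_k\times Y\times C_{k+1}\times C_{k+2}\times\cdots
\]
with the product of the counting measure, of $\lambda$ and of the $p_j$. The map
\[
Z_{k-1}\to Z_k,\qquad(f,y,c_k,c_{k+1},\dots)\mapsto(fc_k,\omega_k(c_k)y,c_{k+1},\dots)
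\]
is a non-singular isomorphism onto its image. Let $Z$ be the increasing union of the $Z_k$.

For $z\in Z_k$, let $f_k(z)\in F_k$ be its first coordinate, and put $f_k=e$ outside $Z_k$. Given $g\in\Gamma$ and $z\in Z$, we have $gf_k(z)\in F_{k-1}F_{k-1}C_k\subset F_k$ for all large $k$. We define $gz$ by multiplying the first coordinate by $g$ at any such level; the result does not depend on $k$. This is a free non-singular action, and it satisfies~\eqref{eq:equiv}.

\begin{lem}\label{lem:biSAT}
The $\Gamma$-space $Z$ is bilaterally SAT.
\end{lem}

\begin{proof}
Let $\iota_k\colon\mathcal L\to L^1(Z)$ be the equivariant contraction sending $\delta_e\otimes\alpha$ to the measure $\delta_e\otimes\alpha\otimes p_{k+1}\otimes p_{k+2}\otimes\cdots$ on $Z_k$. Then $\iota_{k-1}=\iota_kQ_k$. A probability density on $Z_j$ that depends on finitely many coordinates lies in $\iota_k(\mathcal L_1)$ for large $k$. Hence the measures $\iota_j(\rho_i)$ are dense in $\Pc(Z)$. For large odd $k$, any finitely many of them belong to $\iota_k(\mathcal R)$, where $\mathcal R$ is the set used at stage $k$. We conclude by Proposition~\ref{prop:block1}(ii).
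\end{proof}

\subsection{The commutant}
The following proposition completes the proof of Theorem~\ref{thm:space}.

\begin{prop}
We have $\kappa_Z(\Gamma)'\cong\kappa_Y(H)'$.
\end{prop}

\begin{proof}
Write $\kappa=\kappa_Z$. Let $I_k\colon L^2(Y)\to L^2(Z)$ be the isometry that views a function on $Y$ as a function on $\{e\}\times Y\times C_{k+1}\times\cdots\subset Z_k$. By construction,
\begin{equation}\label{eq:I}
I_{k-1}=\sum_{c\in C_k}\sqrt{p_k(c)}\;\kappa(c)\,I_k\,\kappa_Y(\omega_k(c)).
\end{equation}
The isometries $\kappa(f)I_k$, for $f\in F_k$, have orthogonal ranges. They identify $\ell^2(F_k)\otimes L^2(Y)$ with a subspace $\Hc_k$ of $L^2(Z)$. These subspaces increase, and their union is dense.

Let $m\in\kappa_Y(H)'$. By~\eqref{eq:I}, the operators $1\otimes m$ on the spaces $\Hc_k$ are compatible, so they define a bounded operator $\tilde m$ on $L^2(Z)$. It commutes with each $\kappa(g)$. Indeed, a vector of $\Hc_j$ is, for large $k$, a sum of vectors $\kappa(f)I_k\xi$ with both $f$ and $gf$ in $F_k$. Thus $m\mapsto\tilde m$ is an injective $*$-homomorphism into $\kappa(\Gamma)'$. We must show that it is onto.

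Let $T\in\kappa(\Gamma)'$ with $\|T\|\leq1$, and put $m_k=I_k^*TI_k$. The compression of $T$ to $\Hc_k$ is the matrix with entries $I_k^*T\kappa(f'^{-1}f)I_k$, for $f',f\in F_k$.

\smallskip
We claim that this matrix is diagonal. Let $k$ be even, so that \eqref{eq:I} reads $I_{k-1}=\kappa(a)I_k$. Note that $\|\kappa(v)I_k\|=\|v\|_2$ whenever $v$ is supported in $F_k$. For $x\in F_{k-1}^{-1}F_{k-1}\setminus\{e\}$, we therefore have
\[
\|I_{k-1}^*T\kappa(x)I_{k-1}\|=\|I_k^*T\kappa(a^*xa)I_k\|=\Big\|\sum_i(\kappa(v_i)I_k)^*\,T\,\kappa(w_i)I_k\Big\|<\frac1{k|F_{k-1}|}.
\]
So the compression of $T$ to $\Hc_{k-1}$ is within $1/k$ of $1\otimes m_{k-1}$. Now let $j<k$ and let $f\neq f'$ in $F_j$. By the injectivity of the blocks, the ranges of $\kappa(f)I_j$ and $\kappa(f')I_j$ are supported over disjoint subsets of $F_{k-1}$. Hence $\|I_j^*T\kappa(f'^{-1}f)I_j\|\leq1/k$. Letting $k\to\infty$ proves the claim.

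\smallskip
The claim and~\eqref{eq:I} give
\begin{equation}\label{eq:m}
m_{k-1}=\sum_cp_k(c)\,\kappa_Y(\omega_k(c))^*\,m_k\,\kappa_Y(\omega_k(c)).
\end{equation}
Iterating, we get $m_j=\Eb[\kappa_Y(\Omega)^*m_k\kappa_Y(\Omega)]$ for $j<k$, where $\Omega=\omega_k(c_k)\cdots\omega_{j+1}(c_{j+1})$ and the $c_i$ are independent with laws $p_i$. Let $k$ be odd and $h\in H_k$. By Proposition~\ref{prop:block1}(i) and the choice of $E$, the laws of $\Omega$ and of $\Omega h$ are both within $1/k$ of $(\omega_k)_*p_k$. Hence
\[
\|\kappa_Y(h)^*m_j\kappa_Y(h)-m_j\|\leq2/k.
\]
Letting $k\to\infty$, we see that every $m_j$ lies in $\kappa_Y(H)'$. Then \eqref{eq:m} shows that all $m_j$ are equal to a single operator $m$, and $T=\tilde m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
Let $N$ be the hyper-FC-centre of $G$. It is obtained by transfinitely iterating the passage to the subgroup of elements with finite conjugacy class. It is amenable, and it has trivial image in every ICC quotient of $G$. Thus $\Gamma=G/N$ is non-trivial, and so it is ICC. Apply Theorem~\ref{thm:space} and then Proposition~\ref{prop:realize}.
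\end{proof}

\section{Commutants of amenable actions}

To deduce Theorem~\ref{thm:main}, it remains to produce SAT actions of amenable groups with the required commutants. We use contracting automorphisms.

\begin{lem}\label{lem:contract}
Let $Y$ be a second countable locally compact group with its Haar class. Let $U$ be a compact open subgroup, and let $\delta$ be an automorphism with $\delta U\subset U$, $\bigcap_n\delta^nU=\{e\}$ and $\bigcup_n\delta^{-n}U=Y$. Let $H$ be a countable group of affine transformations of $Y$ containing $\delta$ and a dense set of left translations. Then $Y$ is a SAT $H$-space.
\end{lem}

\begin{proof}
Let $\lambda$ be a probability measure in the Haar class, let $A$ be non-null, and let $m\geq0$. By martingale convergence, there are cosets $y_n\delta^nU$ in which the proportion of $A$ tends to~$1$. We may take the translations $y_n$ in $H$. The element $h_n=y_n\delta^{n+m}$ maps $\delta^{-m}U$ onto $y_n\delta^nU$ and scales Haar measure. Hence $\liminf_nh_n\lambda(A)\geq\lambda(\delta^{-m}U)$, and this tends to~$1$ as $m\to\infty$.
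\end{proof}

Recall that a unit vector in $\Hc\otimes\mathcal K$ has \textbf{Schmidt weights} $(s_1,\dots,s_d)$ if it equals $\sum_i\sqrt{s_i}\,e_i\otimes f_i$ for some orthonormal families $(e_i)$ and $(f_i)$.

\begin{lem}\label{lem:Heis}
Let $s=(s_1,\dots,s_d)$ be a probability vector and let $\eps>0$. There are a countable solvable group $H$, a SAT $H$-space $(Y,\lambda)$ and a factorization $L^2(Y,\lambda)=\Hc\otimes\mathcal K$ with the following properties: $\mathcal K$ is infinite-dimensional, $\kappa_Y(H)''=B(\Hc)\otimes1$, and the constant function $\one$ is within $\eps$ of a unit vector with Schmidt weights $s$.
\end{lem}

\begin{proof}
Let $p$ be a prime. Let $Y=\Qb_p^2\times\Qb_p^2\times\Qb_p$ be the Heisenberg group, with product
\[
(x,y,z)(x',y',z')=(x+x',\,y+y',\,z+z'+x\cdot y').
\]
Let $U=Y(\Zb_p)$, and normalize Haar measure so that $U$ has measure~$1$. Choose $A\in\mathrm{GL}_2(\Qb)$ with $A^2=p$. An element $a\in\Qb_p^*$ of valuation $v$ acts on $Y$ by the automorphism
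\[
\delta_a(x,y,z)=(A^vx,\;a\,{}^t\!A^{-v}y,\;az).
\]
We have $\delta_{p^2}(x,y,z)=(px,py,p^2z)$. By Lemma~\ref{lem:contract}, the space $Y$ is SAT under $H=Y(\Qb)\rtimes\Qb^*$. By density, $\kappa_Y(H)''=\kappa_Y(Y\rtimes\Qb_p^*)''$.

Fix a character $\chi$ of the centre $\Qb_p$ with kernel $\Zb_p$. The group $\Qb_p^*$ acts simply transitively on the non-trivial characters of the centre. By Mackey's theorem on normal abelian subgroups~\cite{Mac}, the representation $\kappa_Y$ of $Y\rtimes\Qb_p^*$ is therefore induced from a representation of $Y$ with central character $\chi$, and the two have isomorphic commutants. By the Stone--von Neumann theorem, the inducing representation is a multiple of the Schr\"odinger representation $\pi_\chi$ on $L^2(\Qb_p^2)$. Thus
\[
L^2(Y)=\Hc\otimes\mathcal K,\qquad\kappa_Y=\Pi\otimes1,
\]
where $\Pi=\mathrm{Ind}\,\pi_\chi$ is irreducible.

Let $P$ be the spectral projection of the centre associated with the set $\Zb_p^*\chi$. It is the average over $\Zb_p$ minus the average over $p^{-1}\Zb_p$, both taken in the variable $z$. Hence $\|\one_U-P\one_U\|^2=1/p$, and the same holds for all left and right translates of $U$. The $U$-fixed vectors of $\pi_\chi$ are the multiples of $\one_{\Zb_p^2}$. So the vectors of $P\Hc$ fixed by $U\rtimes\Zb_p^*$ form a line, spanned by a unit vector $e_1$.

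Choose $n_i=(x_i,0,0)$ for $i\geq1$, with $x_1=0$ and the $x_i$ distinct modulo $\Zb_p^2$. Each function $\one_{Un_i^{-1}}$ is fixed by $U\rtimes\Zb_p^*$. Hence
\[
P\one_{Un_i^{-1}}=\sqrt{1-1/p}\;e_1\otimes f_i
\]
for some unit vector $f_i$. These functions have disjoint supports, so the $f_i$ are orthonormal, and $\mathcal K$ is infinite-dimensional. The functions $P\one_{n_iU}$ have disjoint supports as well, so the vectors $e_i=\Pi(n_i)e_1$ are orthonormal. Finally,
\[
P\one_{n_iUn_i^{-1}}=\sqrt{1-1/p}\;e_i\otimes f_i.
\]
It follows that the non-negative function $\sum_{i\leq d}\sqrt{s_i}\,\one_{n_iUn_i^{-1}}$ is within $\sqrt{d/p}+1/p$ of $\sum_{i\leq d}\sqrt{s_i}\,e_i\otimes f_i$. Take $p$ large, add a small everywhere positive function, and normalize. The square of the resulting function is the density of the required measure $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
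By Theorem~\ref{thm:transfer}, it suffices to realize $M$ as $\kappa_Y(H)'$, with $H$ countable amenable and $Y$ SAT.

Let $\Lambda_n\leq\Qb^*$ consist of the elements whose $2$-adic valuation is divisible by $n$. The action of $H=\Qb^d\rtimes\Lambda_n$ on $Y=\Qb_2^d$ is SAT by Lemma~\ref{lem:contract}. The Fourier transform identifies $\kappa_Y(H)'$ with the algebra of $\Lambda_n$-invariant elements of $L^\infty(\Qb_2^d)$. For $d=1$ this algebra is $\Cb^n$. For $d=2$ and $n=1$ it is $L^\infty(\mathbf P^1(\Qb_2))\cong L^\infty([0,1])$.

Now let $M$ be an infinite Araki--Woods factor, defined by states with eigenvalue lists $s^{(1)},s^{(2)},\dots$. Apply Lemma~\ref{lem:Heis} to $s^{(j)}$ and $\eps=2^{-j}$. This gives $H_j$, $(Y_j,\lambda_j)$ and unit vectors $\zeta_j\in\Hc_j\otimes\mathcal K_j$ with Schmidt weights $s^{(j)}$ and $\|\one-\zeta_j\|<2^{-j}$. The amenable group $H=\bigoplus_jH_j$ acts on $(Y,\lambda)=\prod_j(Y_j,\lambda_j)$. The closed convex hull of $H\lambda$ contains all products $\beta_1\otimes\cdots\otimes\beta_n\otimes\lambda_{n+1}\otimes\cdots$ with $\beta_j\in\Pc(Y_j)$. Hence it equals $\Pc(Y)$, and $Y$ is SAT by Lemma~\ref{lem:SAT}.

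Since $\sum_j\|\one-\zeta_j\|<\infty$, we have $L^2(Y)=\bigotimes_j(\Hc_j\otimes\mathcal K_j,\zeta_j)$. The commutation theorem for infinite tensor products (see~\cite{AW}) gives
\[
\kappa_Y(H)'=\bigotimes_j\big(B(\mathcal K_j),\zeta_j\big).
\]
This is an infinite factor with separable predual, and its corner by the support of the product state is $M$. As $M$ is infinite, that support projection is equivalent to~$1$. Hence $\kappa_Y(H)'\cong M$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
The implications (v)~$\Rightarrow$~(i)~$\Rightarrow$~(ii)~$\Rightarrow$~(iii) are clear. Theorem~\ref{thm:main}, applied to a factor of type~III, gives (iii)~$\Rightarrow$~(iv). The implication (iv)~$\Rightarrow$~(v) is proved in~\cite{LZ,Jaw04}. Finally, a finitely generated group has no ICC quotient if and only if it is virtually nilpotent~\cite{DM}; see also~\cite{FHTV}.
\end{proof}

\section{A simple random walk}

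This section is devoted to the proof of Theorem~\ref{thm:simple}. It is independent of the previous ones.

\subsection{The Cayley graph}
Let $k=\Fb_2(\!(t^{-1})\!)$, with $|t|=2$, and put $\mathcal O=\Fb_2[\![t^{-1}]\!]$ and $R=\Fb_2[t]$. Vectors and matrices over $k$ carry the maximum norm.

The matrices $s_i=1+tE_i$ are involutions in $\mathrm{SL}_2(R)$. Each $E_i$ has its image equal to its kernel, and these three lines are distinct. Hence a product of the $E_i$ with no two consecutive factors equal is non-zero. A reduced word of length $n$ in the $s_i$ thus has degree exactly $n$. It follows that $\Lambda=\langle s_1,s_2,s_3\rangle$ is the free product of three groups of order~$2$, and that
\[
\|\gamma\|=2^{|\gamma|}\qquad(\gamma\in\Lambda),
\]
where $|\gamma|$ denotes word length.

Put $V=\mathrm M_2(k)$, $A=\mathrm M_2(R)$ and $U=t^{-1}\mathrm M_2(\mathcal O)$, so that $V=A\oplus U$. Let $\Lambda$ act on $V$ by left multiplication, and let $u\in\mathrm{GL}_2(\mathcal O)$ act by $v\mapsto vu^{-1}$. Consider the locally compact group and compact open subgroup
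\[
\tilde G=V\rtimes(\Lambda\times\mathrm{GL}_2(\mathcal O)),\qquad L=U\rtimes\mathrm{GL}_2(\mathcal O).
\]
The generators in Theorem~\ref{thm:simple} form the subset $\Sigma=\{(E_ib,s_i)\}$ of $A\rtimes\Lambda$.

\begin{lem}\label{lem:Cayley}
We have $\Gamma=A\rtimes\Lambda$. The action of $\Gamma$ on its Cayley graph with respect to $\Sigma$ extends to an action of $\tilde G$, in which $L$ is the stabilizer of the identity vertex.
\end{lem}

\begin{proof}
The points of $\tilde G/L$ are the pairs $(v+\gamma U,\gamma)$. As $V=A\oplus\gamma U$, the group $A\rtimes\Lambda$ acts simply transitively on them. We have
\[
U+s_iU=U+E_i\mathrm M_2(\mathcal O)=U\oplus E_i\mathrm M_2(\Fb_2).
\]
Multiplying by $s_i$ gives $U+s_iU=s_iU\oplus E_i\mathrm M_2(\Fb_2)$. Hence $\Sigma L/L$ consists of the points $(v+s_iU,s_i)$ with $v\in U$, and so it is $L$-invariant. It therefore defines a $\tilde G$-invariant graph on $\tilde G/L$, and $\Gamma L$ is a subgroup of $\tilde G$.

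The subgroup $\Gamma L$ contains $\Lambda$ and $U$. If it contains $t^nU$, then it contains $t^{n+1}(E_1U+E_2U)=t^{n+1}U$. Thus $\Gamma L=\tilde G$, and so $\Gamma=A\rtimes\Lambda$.
\end{proof}

Consequently $\tilde G$ acts non-singularly on the Poisson boundary $(B,\nu)$, and $\kappa_\mu$ extends to a representation $\kappa$ of $\tilde G$. This extension is continuous, because $L$ acts continuously on the space of paths from the identity and preserves its measure. We shall study the spectral measure of $\kappa|_V$.

\subsection{The spectrum of the translations}
Write the random walk as $(v_n,\gamma_n)$. Then $(\gamma_n)$ is the simple random walk on the $3$-regular tree. Almost surely $|\gamma_n|/n\to1/3$, and $\gamma_n$ converges to an end $\xi\in\partial\Lambda$. We regard $\xi$ as a $V$-invariant function on $B$. The prefix of length $m$ of an end $\xi$ is denoted by $\xi_m$.

\begin{lem}\label{lem:row}
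For each $\xi\in\partial\Lambda$, there is a row vector $r_\xi=(1,\theta)$ with $\theta\in k\setminus\Fb_2(t)$ and $\|r_\xi\xi_m\|=O(2^{-m})$. Every row vector $r$ for which $(r\xi_m)_m$ is bounded is a multiple of $r_\xi$.
\end{lem}

\begin{proof}
Multiplying a row of $\xi_n^{-1}$ of maximal norm by $t^{-n}$ gives a unit vector $r_n$ with $\|r_n\xi_n\|=2^{-n}$. For $m\leq n$ we get $\|r_n\xi_m\|\leq2^{-n}2^{n-m}=2^{-m}$. Let $r_\infty$ be a limit point of $(r_n)$. Then $\|r_\infty\xi_m\|\leq2^{-m}$ for all $m$.

The group $\Lambda$ preserves the discrete set $R^2$, so no non-zero multiple of $r_\infty$ lies in $R^2$. We can therefore rescale $r_\infty$ to the stated form. If $(r\xi_m)$ is bounded, then $\det(r,r_\xi)=\det(r\xi_m,r_\xi\xi_m)\to0$, which proves the last assertion.
\end{proof}

\begin{lem}\label{lem:noinv}
There is no non-zero $\kappa(V)$-invariant vector.
\end{lem}

\begin{proof}
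The common prefix of $\gamma_n$ and $\xi$ has length $m_n\geq\min_{j\geq n}|\gamma_j|$, so $m_n/n\to1/3$ almost surely. Hence $\|r_\xi\gamma_n\|=O(2^{|\gamma_n|-2m_n})\to0$. Since $v_{n+1}-v_n\in\gamma_n\mathrm M_2(\Fb_2)$, the sequence $r_\xi v_n$ converges in $k^2$. Its limit depends only on the tail of the sequence of vertices $(v_n+\gamma_nU,\gamma_n)$. We obtain a measurable map $\beta\colon B\to k^2$ with $\beta(vz)=\beta(z)+r_{\xi(z)}v$ for $v\in V$.

A non-zero invariant vector $f$ would give a finite $V$-invariant measure $|f|^2\nu$. Using the matrices $v=\mathrm{diag}(x,0)$, we see that its image under $\beta$ would be invariant under translation by $k\times\{0\}$. This is impossible.
\end{proof}

Let $\psi$ be the character of $k$ that sends $\sum_ja_jt^j$ to $(-1)^{a_{-1}}$. We identify the dual group $\hat V$ with $\mathrm M_2(k)$ through the pairing $\psi(\operatorname{tr}(yv))$. Then
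\[
A^\perp=A,\qquad(\gamma U)^\perp=\{y:y\gamma\in U\}.
\]
The dual actions of $\gamma\in\Lambda$ and $u\in\mathrm{GL}_2(\mathcal O)$ are $y\mapsto y\gamma^{-1}$ and $y\mapsto uy$. Let $\mathfrak m$ be a probability measure on $\hat V$ in the spectral class of $\kappa|_V$. That class is invariant under the compact group $\mathrm{GL}_2(\mathcal O)$. By averaging, we may assume that $\mathfrak m$ itself is invariant.

\begin{lem}\label{lem:spec}
The measure $\mathfrak m$ is carried by the matrices $qr$, where $q$ is a non-zero column vector and $r=(1,\theta)$ with $\theta\notin\Fb_2(t)$.
\end{lem}

\begin{proof}
Multiplication by functions of $\xi$ commutes with $\kappa(V)$, so there is a joint spectral measure on $\partial\Lambda\times\hat V$. The bounded functions $\rho_g=d(g\nu)/d\nu$, for $g\in\Gamma$, span a dense subspace of $L^2(B)$. Indeed, a function orthogonal to all of them has zero Poisson transform, and so it vanishes by martingale convergence.

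Fix $g$, and let $\gamma\in\Lambda$ be longer than the image of $g$ in $\Lambda$. Let $B_\gamma\subset B$ be the event that $\xi$ begins with $\gamma$. A path from $g$ or from the identity that ends in $B_\gamma$ must visit a vertex above $\gamma$. The subgroup $\gamma U\leq V$ fixes all such vertices and preserves $B_\gamma$. By the strong Markov property, it preserves the restrictions of both $g\nu$ and $\nu$ to $B_\gamma$. Hence $\rho_g\one_{B_\gamma}$ is fixed by $\kappa(\gamma U)$.

It follows that the joint spectral measure is carried by the pairs $(\xi,y)$ such that $y\xi_m\in U$ for all large $m$. By Lemma~\ref{lem:row}, both rows of such a $y$ are multiples of $r_\xi$. Finally, $\mathfrak m(\{0\})=0$ by Lemma~\ref{lem:noinv}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
We use the coordinates $y=qr$ of Lemma~\ref{lem:spec}. The group $\mathrm{GL}_2(\mathcal O)$ acts on $q$ alone, and its orbits in $k^2\setminus\{0\}$ are open. Since $\mathfrak m$ is invariant, a Borel set is $\mathfrak m$-null as soon as each of its sections at fixed $r$ is Haar-null in $k^2$.

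For $a\in A\setminus\{0\}$, we have
\[
\det(qr+a)=\det a+r\operatorname{adj}(a)\,q.
\]
Here $r\operatorname{adj}(a)\neq0$, because $\theta$ is irrational. So this is a non-constant affine function of $q$, and $\det(y+a)\neq0$ for $\mathfrak m$-almost every $y$. As $A$ is countable and $\mathfrak m$ is carried by singular matrices, the restriction map $\hat V\to\hat A=\hat V/A$ is injective on a conull Borel set. Therefore
\[
\kappa(A)''=\kappa(V)''\cong L^\infty(\hat V,\mathfrak m).
\]

The functions of $[q]\in\mathbf P^1(k)$ form a unital subalgebra of $\kappa(A)''$. They are $\Lambda$-invariant, so they are central in $\kappa(\Gamma)''$. Since lines in $k^2$ are Haar-null, the distribution of $[q]$ under $\mathfrak m$ has no atoms. Thus the centre of $\kappa(\Gamma)''$ contains a unital diffuse subalgebra, and so it is diffuse. An irreducible subrepresentation would have a minimal central projection as its central support, so there is none.
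\end{proof}

\section{Remaining questions}

Our constructions do not decide several restricted forms of the conjecture. For a hyperbolic group, the boundaries in Theorem~\ref{thm:main} are extensions of the Gromov boundary, and the commuting operators that we construct act along the fibres $Y$. We have not shown that any boundary representation in the sense of~\cite{CKM} is reducible.

\begin{question}
Let $\mu$ be an arbitrary generating measure on a non-elementary hyperbolic group. Is the Koopman representation of its hitting measure on the Gromov boundary irreducible?
\end{question}

The proof of Theorem~\ref{thm:simple} uses an infinite abelian normal subgroup in an essential way.

\begin{question}
Does Conjecture~\ref{conj} hold for finitely supported measures on groups with trivial amenable radical, for instance on $\mathrm{SL}_3(\Zb)$?
\end{question}

\begin{thebibliography}{FHTV19}

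\bibitem[AW68]{AW} H.~Araki and E.~J.~Woods, \emph{A classification of factors}, Publ. Res. Inst. Math. Sci. \textbf{4} (1968), 51--130.

\bibitem[BM11]{BM} U.~Bader and R.~Muchnik, \emph{Boundary unitary representations -- irreducibility and rigidity}, J. Mod. Dyn. \textbf{5} (2011), 49--69; arXiv:1102.3036.

\bibitem[BHO20]{BHO} M.~Bj\"orklund, Y.~Hartman and H.~Oppelmayer, \emph{Random walks on dense subgroups of locally compact groups}, arXiv:2006.15705.

\bibitem[BHM11]{BHM} S.~Blach\`ere, P.~Ha\"issinsky and P.~Mathieu, \emph{Harmonic measures versus quasiconformal measures for hyperbolic groups}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{44} (2011), 683--721.

\bibitem[Bou20]{Bou} K.~Boucher, \emph{Random walks in negative curvature and boundary representations}, arXiv:2001.03932.

\bibitem[CKM21]{CKM} P.-E.~Caprace, M.~Kalantar and N.~Monod, \emph{A type~I conjecture and boundary representations of hyperbolic groups}, arXiv:2110.00190.

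\bibitem[CF25]{CF} K.~Chawla and J.~Frisch, \emph{Non-realizability of the Poisson boundary}, preprint, 2025.

\bibitem[CM07]{CM} C.~Connell and R.~Muchnik, \emph{Harmonicity of quasiconformal measures and Poisson boundaries of hyperbolic spaces}, Geom. Funct. Anal. \textbf{17} (2007), 707--769.

\bibitem[CS91]{CS} M.~Cowling and T.~Steger, \emph{The irreducibility of restrictions of unitary representations to lattices}, J. Reine Angew. Math. \textbf{420} (1991), 85--98.

\bibitem[Dan01]{Dan} A.~I.~Danilenko, \emph{Funny rank-one weak mixing for nonsingular Abelian actions}, Israel J. Math. \textbf{121} (2001), 29--54.

\bibitem[dJ98]{dJ} A.~del Junco, \emph{A simple map with no prime factors}, Israel J. Math. \textbf{104} (1998), 301--320.

\bibitem[DM56]{DM} A.~M.~Duguid and D.~H.~McLain, \emph{FC-nilpotent and FC-soluble groups}, Proc. Cambridge Philos. Soc. \textbf{52} (1956), 391--398.

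\bibitem[EK19]{EK} A.~Erschler and V.~A.~Kaimanovich, \emph{Arboreal structures on groups and the associated boundaries}, arXiv:1903.02095.

\bibitem[FTS94]{FS} A.~Fig\`a-Talamanca and T.~Steger, \emph{Harmonic analysis for anisotropic random walks on homogeneous trees}, Mem. Amer. Math. Soc. \textbf{110} (1994), no.~531.

\bibitem[FHTV19]{FHTV} J.~Frisch, Y.~Hartman, O.~Tamuz and P.~Vahidi Ferdowsi, \emph{Choquet--Deny groups and the infinite conjugacy class property}, Ann. of Math. \textbf{190} (2019), 307--320.

\bibitem[Gar14]{Gar} \L.~Garncarek, \emph{Boundary representations of hyperbolic groups}, arXiv:1404.0903.

\bibitem[Gla23]{Gla} M.~Glasner, \emph{Boundary representations of locally compact hyperbolic groups}, arXiv:2309.12921.

\bibitem[Gli61]{Gli} J.~Glimm, \emph{Type~I $C^*$-algebras}, Ann. of Math. \textbf{73} (1961), 572--612.

\bibitem[Jaw94]{Jaw94} W.~Jaworski, \emph{Strongly approximately transitive group actions, the Choquet--Deny theorem, and polynomial growth}, Pacific J. Math. \textbf{165} (1994), 115--129.

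\bibitem[Jaw04]{Jaw04} W.~Jaworski, \emph{Countable amenable identity excluding groups}, Canad. Math. Bull. \textbf{47} (2004), 215--228.

\bibitem[KV83]{KV} V.~A.~Kaimanovich and A.~M.~Vershik, \emph{Random walks on discrete groups: boundary and entropy}, Ann. Probab. \textbf{11} (1983), 457--490.

\bibitem[LZ98]{LZ} V.~Lin and M.~Zaidenberg, \emph{Liouville and Carath\'eodory coverings in Riemannian and complex geometry}, Amer. Math. Soc. Transl. Ser.~2 \textbf{184} (1998), 111--130.

\bibitem[Ma22]{Ma} B.~Ma, \emph{Boundary representations of mapping class groups}, arXiv:2208.10223.

\bibitem[Mac58]{Mac} G.~W.~Mackey, \emph{Unitary representations of group extensions.~I}, Acta Math. \textbf{99} (1958), 265--311.

\bibitem[Mar75]{Mar} O.~Mar\'echal, \emph{Une remarque sur un th\'eor\`eme de Glimm}, Bull. Sci. Math. \textbf{99} (1975), 41--44.

\bibitem[Neu54]{Neu} B.~H.~Neumann, \emph{Groups covered by permutable subsets}, J. London Math. Soc. \textbf{29} (1954), 236--248.

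\bibitem[Rau77]{Rau} A.~Raugi, \emph{Fonctions harmoniques sur les groupes localement compacts \`a base d\'enombrable}, Bull. Soc. Math. France M\'em. \textbf{54} (1977), 5--118.

\bibitem[Ros81]{Ros} J.~Rosenblatt, \emph{Ergodic and mixing random walks on locally compact groups}, Math. Ann. \textbf{257} (1981), 31--42.

\bibitem[Wil90]{Wil} G.~A.~Willis, \emph{Probability measures on groups and some related ideals in group algebras}, J. Funct. Anal. \textbf{92} (1990), 202--263.

\end{thebibliography}

\end{document}
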